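\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\BB}{{\mathbb B}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\ov}{\overline}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{\bf Critical regularity for proper holomorphic maps between balls in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to a quarter of a derivative, the boundary regularity that forces a proper holomorphic map from $\BB^n$ to $\BB^N$ to be rational, when $n$ is large and $N$ is polynomial in $n$. Maps of class $C^\alpha$ are rational if $N\le n^{4\alpha-\eps}$, and need not be if $N\ge n^{4\alpha+1+\eps}$.
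\end{abstract}

\section{Introduction}

Write $\BB^n$ for the unit ball of $\CC^n$, $n\ge2$. Let $Prop_\alpha(\BB^n,\BB^N)$ be the set of proper holomorphic maps $\BB^n\to\BB^N$ of class $C^\alpha$ on the closed ball, and let $Rat(\BB^n,\BB^N)$ be the set of rational proper holomorphic maps. The latter are holomorphic on a neighborhood of the closed ball (Cima--Suffridge \cite{CS90}), so they belong to every class $Prop_\alpha$.

When $N=n$, every proper holomorphic map is an automorphism, by Alexander's theorem \cite{A77}. When $N>n$, the classification theory has been organized around two conjectures on rational maps, and both were recently settled. The gap conjecture of Huang--Ji--Yin was proved by Wang--Yue--Zhou \cite{WYZ26}. D'Angelo's bound $\deg F\le (N-1)/(n-1)$ for $n\ge3$ was proved for $N=4n-6$, $n\ge7$, by Ji--Yin \cite{JY20}, and for $N<n^2+\binom{n-2}{2}$ by Chen--Gao--Yin--Yuan \cite{CGYY26}. It fails for large $N$ \cite{Gr26,CGYY26}.

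\medskip

A third problem decides to which maps this theory applies: \emph{how much boundary regularity makes a proper holomorphic map rational?} Some regularity is needed. L\o w \cite{Lo85} and Forstneri\v c \cite{Fo86} constructed nonrational examples, Dor \cite{Do90} and Hakim \cite{Ha90} obtained continuous ones in codimension one, and Stens\o nes \cite{St96} obtained H\"older continuous ones. In the other direction, Forstneri\v c \cite{Fo89} proved that $C^{N-n+1}$ is enough, following work in codimension one by Webster \cite{We79} and Cima--Suffridge \cite{CS83}. Whether this exponent is optimal was left open (see \cite{Mi03}). A fixed exponent is known to suffice in low codimension: $C^2$ for $N\le 2n-1$ (Huang \cite{Hu99}, Huang--Ji \cite{HJ01}), and $C^3$ for $N\le n(n+1)/2$ (Huang--Ji--Xu \cite{HJX05}). H\"older exponents above $1/2$ suffice for maps with a Zariski dense group of symmetries \cite{HPS26}.

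\medskip

Our main result answers this question in high dimension, up to a factor $n^{1+\eps}$ in the target dimension.

\begin{thm}\label{main}
For all $\alpha>0$ and $\eps>0$ there is $n_0$ such that the following hold for $n\ge n_0$.
\begin{enumerate}
\item[(1)] If $N\le n^{4\alpha-\eps}$, then every proper holomorphic map $\BB^n\to\BB^N$ that is $C^\alpha$ up to the boundary near one boundary point is rational.
\item[(2)] If $N\ge n^{4\alpha+1+\eps}$, then $Prop_\alpha(\BB^n,\BB^N)$ contains a map that is not smooth near any boundary point. In particular, this map is not rational.
\end{enumerate}
\end{thm}

For instance, $C^2$ maps are rational for $N\le n^{8-\eps}$ but not in general for $N\ge n^{9+\eps}$. For $C^3$ maps the range $N\le n(n+1)/2$ of \cite{HJX05} becomes $N\le n^{12-\eps}$. Let $\alpha(n,N)$ be the infimum of those $\alpha$ for which $Prop_\alpha(\BB^n,\BB^N)=Rat(\BB^n,\BB^N)$. If $N=\lfloor n^\beta\rfloor$ with $\beta\ge1$ fixed, then
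\[
\frac{\beta-1}{4}-o(1)\le\alpha(n,N)\le\frac{\beta}{4}+o(1)\qquad(n\to\infty),
\]
whereas Forstneri\v c's theorem gives $\alpha(n,N)\le N-n+1$.

All gap intervals lie below $(\sqrt{2n}+1)n$. Hence part (1), together with \cite{JY20,WYZ26,CGYY26}, extends the known classification results to H\"older continuous maps.

\begin{cor}
Let $n$ be large in terms of $\alpha$, and let $F:\BB^n\to\BB^N$ be proper, holomorphic, and $C^\alpha$ near one boundary point. If $\alpha>1/4$ and $N\le 4n-6$, then $F$ is rational of degree at most $3$. If $\alpha>3/8$ and $N$ lies in a gap interval, then $F$ is equivalent to a map of the form $(G,0)$. If $\alpha>1/2$ and $N<n^2+\binom{n-2}2$, then $F$ is rational of degree at most $(N-1)/(n-1)$.
\end{cor}

We do not decide what happens between $n^{4\alpha}$ and $n^{4\alpha+1}$, and we do not compute $n_0$. Part (1) is empty for $\alpha\le1/4$.

The exponent $4\alpha$ has the following origin. If a wave of amplitude $a$ has $N$ components, its squared norm fluctuates by about $a^2/\sqrt N$ at least. In high dimension this fluctuation can only be cancelled by waves whose frequency is about $n$ times larger. For amplitudes decaying like (frequency)$^{-\alpha}$, this requires $N^{-1/2}\lesssim n^{-2\alpha}$.

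Several of the tools are borrowed. Part (1) uses the positivity of the Fischer inner product, in the spirit of Newman--Shapiro \cite{NS66}, and the spans of CR derivatives from \cite{Fo89}. A similar threshold, at a degree comparable to the dimension, occurs for sums of squares on spheres \cite{FF21}. Part (2) is an iteration in the style of Nash \cite{Na54} and K\"all\'en \cite{Ka78}, built from sums of peak functions as in \cite{Lo85,Fo86}, with signs chosen by the Lov\'asz local lemma.

\medskip

Section 2 collects known facts and elementary estimates. In Section 3 we deduce Theorem \ref{main} from three propositions, which are proved in Sections 4--6.

\section{Preliminaries}

We write $S=\p\BB^n$, $\la z,w\ra=\sum z_i\ov{w_i}$, and $\sigma$ for the invariant probability measure on a sphere. We will use Forstneri\v c's theorem in its local form.

\begin{thm}[{\cite[Theorem 1.4]{Fo89}}]\label{forst}
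Let $N>\nu\ge2$. A proper holomorphic map $\BB^\nu\to\BB^N$ that is $C^{N-\nu+1}$ up to the boundary near one boundary point is rational of degree at most $N^2(N-\nu+1)$.
\end{thm}

Next we recall the Fischer inner product $(\cdot,\cdot)$ on polynomials in $\eta,\ov\eta$, where $\eta\in\CC^m$ and $m\ge2$. The monomials $\eta^a\ov\eta^b$ are orthogonal and have squared norm $a!\,b!$. The adjoint of multiplication by $|\eta|^2$ is $\Delta=\sum\p_{\eta_i}\p_{\ov\eta_i}$. Let $\PP_s$ be the space of real-valued polynomials of bidegree $(s,s)$. We call $P\in\PP_s$ \emph{positive}, and write $P\succeq0$, if $P=\sum|f_i|^2$ with $f_i$ holomorphic. Put $(m)_s=m(m+1)\cdots(m+s-1)$.

\begin{lem}\label{fischer}
Let $P\in\PP_s$.
\begin{enumerate}
\item[(a)] If $P,P'\succeq0$, then $(P,P')\ge0$ and $\Delta P\succeq0$.
\item[(b)] If $P=\sum_{i=1}^N|f_i|^2$ and $\tau=\Delta^sP/s!$, then $\tau/\sqrt N\le\|P\|\le\tau$ and $\int P\,d\sigma=\tau/(m)_s$.
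\item[(c)] If $h\in\PP_s$ is harmonic and $P'\in\PP_k$, then $\int hP'd\sigma=0$ for $k<s$, and
\[
\int hP'\,d\sigma=\frac{(h,\Delta^{k-s}P')}{(k-s)!\,(m)_{k+s}}\qquad\text{for }k\ge s.
\]
\item[(d)] The orthogonal projection of $P$ to the harmonic polynomials is $P+\sum_{i=1}^sc_i|\eta|^{2i}\Delta^iP$, where $|c_i|\le1/(i!\,m^i)$.
\end{enumerate}
\end{lem}

\begin{proof}
Parts (a) and (b) follow from the identities $(|f|^2,|g|^2)=|(f,g)|^2$, $\Delta|f|^2=\sum|\p_if|^2$, $\Delta^s|f|^2=s!\|f\|^2$ and $\int|f|^2d\sigma=\|f\|^2/(m)_s$. For $Q\in\PP_u$ we have
\[
\Delta(|\eta|^{2i}Q)=i(m+2u+i-1)|\eta|^{2i-2}Q+|\eta|^{2i}\Delta Q.
\]
This gives (d), with $c_0=1$ and $c_i=-c_{i-1}/\big(i(m+2s-i-1)\big)$. It also reduces (c) to the case where $P'\in\PP_s$ is harmonic. In that case both sides are invariant inner products on an irreducible $U(m)$-module, and they agree on $\eta_1^s\ov\eta_2^s$.
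\end{proof}

The remaining lemmas serve part (2). For $x,y\in S$ put $d(x,y)=|1-\la x,y\ra|$. By \cite[5.1.2 and 5.1.4]{Ru80}, $\sqrt d$ is a metric and
\begin{equation}\label{vol}
2^{-n}r^n\le\sigma\{y:\ d(x,y)<r\}\le2^nr^n\qquad(0<r\le2).
\end{equation}
For $0<\rho\le1$ define
\[
\KK_\rho(z,y)=c_\rho\,(1+\rho-\la z,y\ra)^{-2n},\qquad
P_\rho u(x)=\int_S|\KK_\rho(x,y)|^2u(y)\,d\sigma(y),
\]
where $c_\rho>0$ is chosen so that $P_\rho1=1$ on $S$. The operators $P_\rho$ are contractions in the sup norm. They act by scalars on the spaces of bigraded spherical harmonics, so they commute with each other.

Since $(\rho+d)/2\le|1+\rho-\la x,y\ra|\le\rho+d$, the estimate (\ref{vol}) gives
\begin{equation}\label{K1}
c_\rho\le8^n\rho^{3n/2},\qquad|\KK_\rho(x,y)|\le32^n\rho^{-n/2}\big(1+d(x,y)/\rho\big)^{-2n}.
\end{equation}
Summing over dyadic shells, the integral of $|\KK_\rho(x,\cdot)|^2$ over $\{d\ge R\rho\}$ is at most $(C/R)^{3n}$, with $C$ absolute. Hence, for $n\ge l$,
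\begin{equation}\label{K2}
\int_S|\KK_\rho(x,y)|^2\big(1+d(x,y)/\rho\big)^l\,d\sigma(y)\le C_l,
\end{equation}
with $C_l$ independent of $n$ and $\rho$.

For $0<t\le1$, consider the following neighborhood of $S$ in its complexification:
\[
\Omega_t=\{(z,w)\in\CC^n\times\CC^n:\ \la z,w\ra=1,\ |z|^2\le1+t,\ |w|^2\le1+t\}.
\]

\begin{lem}\label{smooth}
Let $u(z,w)$ be holomorphic in $(z,\ov w)$ near $\Omega_t$, with $|u|\le1$ on $\Omega_t$, and put $u(x)=u(x,x)$ for $x\in S$. If $\rho\le t$ and $n\ge l$, then $\sup_S|(I-P_\rho)^lu|\le C_l(\rho/t)^{l/2}$, with $C_l$ independent of $n$.
\end{lem}

\begin{proof}
Write $y\in S$ as $e^{i\phi}(\cos\psi\,e_1+\sin\psi\,v)$, where $v\perp e_1$ is a unit vector, $|\phi|\le\pi$ and $0\le\psi\le\pi/2$. The skew-Hermitian matrix $X=i\phi I+\psi(ve_1^*-e_1v^*)$ satisfies
\[
e^Xe_1=y,\qquad\|X\|\le C\sqrt{d(e_1,y)},\qquad|\la Xe_1,e_1\ra|\le Cd(e_1,y).
\]
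Let $y_1,\dots,y_l$ be independent with law $|\KK_\rho(e_1,y)|^2d\sigma(y)$, let $X_i$ be the corresponding matrices, and put $D=\sum d(e_1,y_i)$. For $g\in U(n)$ and $s\in\CC^l$ set
\[
z(s)=g\,e^{s_1X_1}\cdots e^{s_lX_l}e_1,\qquad\Psi(s)=u(z(s),z(\ov s)).
\]
Then $(P_\rho-I)^lu(ge_1)$ is the expectation of the mixed difference of $\Psi$ over $\{0,1\}^l$.

By analytic continuation, $\la z(s),z(\ov s)\ra=1$. If $|s_i|\le R$, where $R\ge1$ and $R^2D\le1$, expanding the exponentials gives $|z(s)|^2\le1+C_lR^2D$. Take $R=c_l\sqrt{t/D}$ with $c_l$ small. If $R\ge2$, then $\Psi$ is holomorphic and bounded by $1$ on the polydisc of radius $R$, so the mixed difference is at most $(R-1)^{-l}$. If $R<2$, it is at most $2^l$. In both cases it is at most $C_l(D/t)^{l/2}$, and (\ref{K2}) finishes the proof.
\end{proof}

For $y\in S$ write $z=z_1y+z'$ with $z'\perp y$. Give $z'$ weight $1$ and $z_1-1$ weight $2$. For a fixed $k\ge0$, let ${\cal T}_yh$ be the part of weight at most $k$ in the Taylor series of $h$ at $y$.

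\begin{lem}\label{taylor}
Let $h$ be a vector-valued holomorphic map with $|h|\le1$ on $\{|z|^2\le1+t\}$. On this ball,
\[
|h(z)-{\cal T}_yh(z)|\le C_k(D/t)^{(k+1)/2},\qquad D=|z_1-1|+|z'|^2.
\]
\end{lem}

\begin{proof}
The function $\tau\mapsto h(y+\tau z'+\tau^2(z_1-1)y)$ is bounded by $1$ for $|\tau|\le R=\sqrt{t/(4D)}$. Its Taylor polynomial of degree $k$, evaluated at $\tau=1$, is ${\cal T}_yh(z)$. If $R\ge2$, the remainder is at most $2R^{-k-1}$. If $R<2$, both $h(z)$ and ${\cal T}_yh(z)$ are bounded by $C_kR^{-k-1}$.
\end{proof}

\section{Proof of Theorem \ref{main}}

In this section we prove the theorem assuming Propositions \ref{boot}, \ref{reg} and \ref{step}.

For a holomorphic map $F:\BB^n\to\BB^N$, an integer $j\ge0$ and $0<s<1$, put
\[
f_{j,s}(z)=s^j\,\frac{\p^j}{\p r^j}F(rz)\Big|_{r=1-s}.
\]
This map is holomorphic for $|z|<1/(1-s)$, and $|f_{j,s}|\le j!$ on $S$ by Cauchy's estimate. For $j\ge1$, Taylor's formula reads
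\begin{equation}\label{radial}
F=F_*+\frac1{(j-1)!}\int_0^{s_0}f_{j,s}\,\frac{ds}s,\qquad F_*=\sum_{i<j}\frac{f_{i,s_0}}{i!}.
\end{equation}

The first proposition says that regularity improves by itself, in the $L^4$ sense.

\begin{prop}\label{boot}
Let $F$ be as in Theorem \ref{main}(1), with $n$ large in terms of $\alpha$ and $\eps$. Then there are an open cap $S'\subset S$, a number $\gamma>(\log n)^2$ and an integer $j>\gamma$ such that $\|f_{j,s}\|_{L^4(S')}=O(s^\gamma)$ as $s\to0$.
\end{prop}

The second one lowers the hypothesis of Theorem \ref{forst}.

\begin{prop}\label{reg}
Let $2\le\nu<N<\binom{\nu-1+k}k$. A proper holomorphic map $\BB^\nu\to\BB^N$ that is $C^{k+1}$ near one boundary point is rational of degree at most $N^3$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}(1)]
Put $k=\lceil\log_2N\rceil+1$ and $\nu=k+1$. Then $\binom{\nu-1+k}k\ge2^k>N$ and $\nu=O(\log n)$. By Proposition \ref{boot},
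\[
\int_0^{1/2}s^{-4(\gamma-1)}\int_{S'}|f_{j,s}|^4\,d\sigma\,ds<\infty.
\]
By Fubini's theorem, for almost every $\nu$-dimensional linear subspace $\Pi$ meeting $S'$, the same integral over $S'\cap\Pi$ is finite. Fix such a $\Pi$.

We have $f_{j,s}(z)=(s/(1-s))^jh((1-s)z)$, where $h(z)=\p_r^jF(rz)|_{r=1}$ is holomorphic. The mean value inequality on balls of radius $(1-|z|)/2$ in $\Pi$ gives
\[
|h(z)|\le C(1-|z|)^{\gamma-1-\nu/2-j}
\]
for $z\in\Pi\cap\BB^n$ near a given point of $S'\cap\Pi$. By Cauchy's estimates, the derivatives of order $i$ of $f_{j,s}|_\Pi$ are $O(s^{\gamma-1-\nu/2-i})$ on the closed ball near that point. This exponent is positive for $i\le k+1$, because $\gamma>(\log n)^2$. So (\ref{radial}) shows that $F|_\Pi$ is $C^{k+1}$ there. By Proposition \ref{reg}, $F|_\Pi$ is rational of degree at most $N^3$.

Take a small polydisc $D\subset\BB^n\setminus\{0\}$ whose radial projection lies in $S'$. Every complex line meeting $D$ is a limit of lines contained in subspaces $\Pi$ as above. A locally uniform limit of rational functions of bounded degree is rational. Thus $F|_D$ is rational in each variable separately, and therefore rational by Hurwitz's theorem \cite[Chapter IX]{BM48}.
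\end{proof}

We turn to part (2). After slightly increasing $\alpha$ and decreasing $\eps$, it suffices to treat $2\alpha\notin\mathbb Z$ and to find one map with $N\le Cn^{(1+\eps)(4\alpha+1)}$; zero components can then be appended. In this part, constants $C$ depend only on $\alpha$ and $\eps$, constants $C_n$ may also depend on $n$, and $n$ is large. Set
\begin{gather*}
k=\lfloor2\alpha\rfloor,\qquad\kappa=\tfrac{k+1}2-\alpha>0,\qquad B=4(1+\alpha)(1+\eps),\\
\lambda=n^{1+\eps},\qquad M=\lceil\lambda^{4\alpha+1}\rceil,\qquad R=n^{3B},\\
\rho_q=\rho_0\lambda^{-q},\qquad t_q=\rho_q/n,\qquad a_q=\rho_q^\alpha,\qquad\KK_q=\KK_{\rho_q},\qquad P_q=P_{\rho_q}.
\end{gather*}
The number $\rho_0$ will be small in terms of $n$. Fix an integer $H$ with $\kappa H\ge(3B+1)(k+1)+1$.

The target $\CC^N$ is the orthogonal sum of a \emph{base block} $\CC^{\binom{n+k}k}$ and of $H$ copies of $\CC^M$ indexed by $\mathbb Z/H\mathbb Z$. Thus $N\le(H+1)M$, as required. Let $\Phi$ be the monomial map into the base block with $|\Phi(z)|^2=\frac1{k+1}\sum_{i=0}^k|z|^{2i}$, and put $F_0=\sqrt{1-a_1^2}\,\Phi$.

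We call a holomorphic map $W_q=W_q^0+W_q^1$ on $\{|z|<1+\rho_q\}$ \emph{admissible} if $W_q^0$ takes values in the base block, $W_q^1$ takes values in the block $q\bmod H$, and
\begin{equation}\label{adm}
|W_q^0|\le a_q,\qquad|W_q^1|\le C_0a_q\qquad\text{on }\{|z|^2\le1+t_q\}.
\end{equation}
We write $F_q=F_0+W_1+\dots+W_q$.

\begin{prop}\label{step}
There is $C_0=C_0(\alpha,\eps)$ such that the following holds if $n$ is large and $\rho_0$ is small in terms of $n$. Let $q\ge1$, let $W_1,\dots,W_{q-1}$ be admissible, and let $b:S\to[a_q^2/2,2a_q^2]$ be continuous. Then there is an admissible $W_q$ with these properties.
\begin{enumerate}
\item[(a)] The function
\[
E_q(z,w)=\la F_q(z),F_q(w)\ra-\la F_{q-1}(z),F_{q-1}(w)\ra-\int_Sb(y)\KK_q(z,y)\ov{\KK_q(w,y)}\,d\sigma(y)
\]
satisfies $|E_q|\le n^{-\eps/4}a_{q+1}^2$ on $\Omega_{t_q}$.
\item[(b)] $|W_q^1|\ge a_q/2$ on $S$, and $|W_q^1(z)|\le2^{-n}a_q$ for $1/2\le|z|\le1-R\rho_q$.
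\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}(2)]
Fix an integer $l$ with $\eps l/2\ge2\alpha(1+\eps)+1$, and put $Q_q=(I-P_q)^l$. On $S$ define $u_q=1-|F_q|^2-a_{q+1}^2$, so that $u_0=0$. We construct the $W_q$ inductively so that
\begin{equation}\label{ind}
\sup_S|u_q|\le2^{-l-2}a_{q+1}^2.
\end{equation}
Assuming this for $q-1$, the function
\[
b=a_q^2-a_{q+1}^2+\sum_{i=0}^{l-1}(I-P_q)^iu_{q-1}
\]
takes values in $[a_q^2/2,2a_q^2]$. Let $W_q$ be given by Proposition \ref{step}. We have $P_qb=a_q^2-a_{q+1}^2+u_{q-1}-Q_qu_{q-1}$, and hence $u_q=Q_qu_{q-1}-E_q$. Since the $Q_p$ commute,
\[
u_q=-E_q-\sum_{p<q}(Q_{q-1}\cdots Q_{p+1})\,Q_qE_p.
\]
Each $Q_p$ has norm at most $2^l$, and $\rho_q/t_p\le n^{-\eps(q-p)}$ for $p<q$. Lemma \ref{smooth} therefore gives
\[
\sup_S|u_q|\le n^{-\eps/4}a_{q+1}^2\Big(1+C\sum_{i\ge1}\big(2^ln^{-\eps l/2}\lambda^{2\alpha}\big)^i\Big)\le Cn^{-\eps/4}a_{q+1}^2.
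\]
This proves (\ref{ind}) for large $n$.

By (\ref{adm}) and Cauchy's estimates, $\|W_q\|_{C^i(\ov{\BB^n})}\le C_{n,i}\,\rho_q^{\alpha-i}$ for all $i\geq 0$. Since the $\rho_q$ decrease geometrically and $\alpha\notin\mathbb Z$, the map $F=\lim F_q$ is $C^\alpha$ on the closed ball. By (\ref{ind}), $|F|=1$ on $S$.

We claim that $F$ is not $C^{k+1}$ near any $x\in S$. Fix $q$, put $s=R\rho_q$, and consider
\[
\Lambda h=\sum_{i=0}^{k+1}(-1)^i\binom{k+1}i\,h\big((1-is)x\big).
\]
The component of $F$ in the block $q\bmod H$ is $G=\sum_{p\equiv q}W_p^1$. For $p<q$, the bound (\ref{adm}) and Cauchy's estimate give
\[
|\Lambda W_p^1|\le Ca_p(s/t_p)^{k+1}\le Ca_q(nR)^{k+1}\lambda^{-\kappa(q-p)}.
\]
By the choice of $H$, the sum of these terms over $p\equiv q$, $p<q$, is at most $Ca_q/n$. For $p\ge q$, property (b) gives $|\Lambda W_p^1-W_p^1(x)|\le C2^{-n}a_p$. Consequently
\[
|\Lambda G|\ge|W_q^1(x)|-C(n^{-1}+2^{-n}+\lambda^{-\alpha})a_q\ge\rho_q^\alpha/4.
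\]
If $F$ were $C^{k+1}$ near $x$, we would have $\Lambda G=O(\rho_q^{k+1})$ as $q\to\infty$. This is impossible, since $k+1>\alpha$, and the claim follows.

In particular $F$ is nonconstant, so it is a proper map $\BB^n\to\BB^N$ by the maximum principle. It is not rational by \cite{CS90}.
\end{proof}

\section{Proof of Proposition \ref{boot}}

The proof rests on the following inequality. Up to an error that becomes negligible for large $j$, it bounds the part of degree $j$ of a sphere map by the part of degree larger than $J$, where $J$ may be almost as large as the dimension.

\begin{lem}\label{key}
Let $G:\BB^m\to\CC^N$ be holomorphic and continuous up to the boundary, with $|G|=1$ on $\p\BB^m$. Let $G=\sum G_k$ be its homogeneous expansion, and put $V_l=(\sum_{k\ge l}|G_k|^2)^{1/2}$. If $1\le j_0\le j\le J\le m/2$, then, with norms taken on $\p\BB^m$,
\[
\|G_j\|_{L^2}\le3\cdot2^jj!\,\Big(N^{1/4}\|V_{J+1}\|_{L^4}+\big(Nm^{j_0}(J/m)^j\big)^{1/2}\|V_{j_0}\|_{L^2}\Big).
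\]
\end{lem}

\begin{proof}
Put $p_k=|G_k|^2$, $\mu_k=\int p_k\,d\sigma$, $\theta=J/m$, $\Lambda=\|V_{J+1}\|_{L^4}^2$ and $E=\sum_{k\ge j_0}\mu_k$. We may assume $\mu_j>0$. Parseval's identity on the circles $e^{i\phi}\eta$ gives $\sum_kp_k=1$ on the sphere. For $0\le s\le j$ define the positive elements
\[
A_s=\frac{\Delta^{j-s}p_j}{(m)_j},\qquad M_s=\sum_{k=s}^J\frac{\Delta^{k-s}p_k}{(k-s)!\,(m)_{k+s}}
\]
of $\PP_s$, and put $x_s=m^s(A_s,M_s)\ge0$. We bound $x_s$ from above and from below for $j_0\le s\le j$.

Let $h$ be the harmonic projection of $A_s$. Since $\int h\,d\sigma=0$, Lemma \ref{fischer}(c) gives
\[
(h,M_s)=\int h\sum_{k\le J}p_k\,d\sigma=-\int hV_{J+1}^2\,d\sigma\le m^{-s}\|A_s\|\Lambda.
\]
As $\Delta^iA_s=A_{s-i}$, parts (d) and (a) of that lemma yield
\[
x_s\le\|A_s\|\Lambda+\sum_{i=1}^s\frac{m^{s-i}}{i!}\,(A_{s-i},\Delta^iM_s).
\]
Comparing the coefficients of $\Delta^{k-s+i}p_k$ shows that $\theta^iM_{s-i}-\Delta^iM_s\succeq0$. So the $i$-th term of the sum is at most $\theta^ix_{s-i}/i!$. We use this when $s-i\ge j_0$. When $s-i<j_0$ we use instead Lemma \ref{fischer}(b), which gives $\|A_{s-i}\|\le j!\,\mu_j$ and
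\[
\|\Delta^iM_s\|\le\Delta^sM_s=\sum_{k=s}^J\frac{k!\,(m)_k\,\mu_k}{(k-s)!\,(m)_{k+s}}\le\theta^sE.
\]
Altogether,
\[
x_s\le\|A_s\|\Lambda+\sum_{i=1}^{s-j_0}\frac{\theta^i}{i!}\,x_{s-i}+2\,j!\,m^{j_0}\theta^s\mu_jE.
\]
Let $a$ and $\xi$ be the maxima of $(2\theta)^{j-s}\|A_s\|$ and of $(2\theta)^{j-s}x_s$ over $j_0\le s\le j$. Multiply the last inequality by $(2\theta)^{j-s}$. Since $\sum_{i\ge1}2^{-i}/i!<2/3$, we obtain
\begin{equation}\label{upper}
\xi\le3\big(a\Lambda+2^{j+1}j!\,m^{j_0}\theta^j\mu_jE\big).
\end{equation}

For the lower bound, keep only the term $k=j$ in $M_s$. It equals $A_s/\big((j-s)!\,(m+j)_s\big)$, and $(m+j)_s\le(2m)^s$. Hence $x_s\ge\|A_s\|^2/(2^jj!)$. Take the index $s$ at which $a$ is attained. There $\|A_s\|\ge a$, because $2\theta\le1$. Therefore
\[
\xi\ge a^2/(2^jj!).
\]
Finally, $p_j$ is a sum of $N$ squares, so $a\ge\|A_j\|\ge\mu_j/\sqrt N$. Dividing (\ref{upper}) by $a$, we find
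\[
\mu_j\le\sqrt N\,a\le6\cdot4^j(j!)^2\big(\sqrt N\Lambda+Nm^{j_0}\theta^jE\big),
\]
which implies the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{boot}]
Choose $p_0\in S$ and $0<r_0\le1/2$ such that $F$ is $C^\alpha$ on $\{z\in\ov{\BB^n}:|z-p_0|\le2r_0\}$. For $0<\delta<r_0$ put
\[
S_\delta=\{\zeta\in S:\ |\zeta-p_0|<r_0-\delta\},\qquad Y_\delta(s)=\|f_{j,s}\|_{L^4(S_\delta)}.
\]
For $j>\gamma$, let $(P_{\gamma,j})$ be the statement that
\[
Y_\delta(s)\le C'(s/\delta^2)^\gamma\qquad\text{whenever }0<s\le\delta^2<r_0^2.
\]
Here and below, $C'$ may depend on $F,n,j,\gamma$. The letter $c$ denotes a small absolute constant.

The hypothesis gives $(P_{\alpha,j})$ for all $j>\alpha$. Also $(P_{\gamma,j})$ implies $(P_{\gamma,j+1})$. For $s\le c\delta^2$ this follows from Cauchy's formula on the circle $|r-(1-s)|=s/2$ and the invariance of $\sigma$, after replacing $\delta$ by $\delta/2$. For larger $s$ it is trivial. It therefore suffices to find $A=A(\alpha,\eps)>2$ such that, for $n$ large,
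\begin{equation}\label{double}
(P_{\gamma,j})\Longrightarrow(P_{2\gamma,j})\qquad\text{if }\alpha\le\gamma\le(\log n)^2\text{ and }j=\lceil A\gamma\rceil.
\end{equation}
We fix $\gamma$, and let $m=n-1$ and $j_0=\lceil8\gamma\rceil+4$. The integers $j$ and $J$, with $j_0\le j\le J\le m/2$, are specified in Step 3. Let $s_0=c\delta^2$ and $0<\rho\le s_0$.

\medskip

{\bf Step 1: slices.} Let $(x,\eta)$ be a uniformly distributed orthonormal pair in $\CC^n$, and write
\[
F(\sqrt{1-\rho}\,x+\tau\sqrt\rho\,\eta)=\sum_kG_k(x,\eta)\tau^k,\qquad V_l=\Big(\sum_{k\ge l}|G_k|^2\Big)^{1/2}.
\]
For fixed $x\in S_{3\delta/4}$, the $G_k(x,\cdot)$ are the homogeneous parts of a map on the unit ball of $x^\perp$ to which Lemma \ref{key} applies. We denote by $\|\cdot\|$ the $L^4$ norm over the pairs with $x\in S_{3\delta/4}$.

The vectors $\zeta=\sqrt{1-\rho}\,x+\sqrt\rho\,\eta$ and $u=\sqrt\rho\,x-\sqrt{1-\rho}\,\eta$ again form a uniformly distributed orthonormal pair, and
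\[
\sqrt{1-\rho}\,x+\tau\sqrt\rho\,\eta=(1-\rho+\tau\rho)\zeta+(1-\tau)\sqrt{\rho(1-\rho)}\,u.
\]
By the mean value property, the average of $F$ at this point over $u$ is $F((1-\rho+\tau\rho)\zeta)$. Comparing the coefficients of $\tau^j$, we get
\[
f_{j,\rho}(\zeta)=j!\;\mathbb E[\,G_j\mid\zeta\,].
\]
Since $|\zeta-x|\le\sqrt{2\rho}\le\delta/4$, Jensen's inequality gives $Y_\delta(\rho)\le j!\,\|G_j\|$.

For holomorphic forms $f,g$ of degree $j$, the Cauchy--Schwarz inequality shows that the Fischer norms satisfy $\|fg\|^2\le\binom{2j}j\|f\|^2\|g\|^2$. Hence $\|G_j(x,\cdot)\|_{L^4}\le2^{j/2}\|G_j(x,\cdot)\|_{L^2}$. Applying Lemma \ref{key} and integrating in $x$, we obtain
\begin{equation}\label{Y}
Y_\delta(\rho)\le3^{j+1}(j!)^2\Big(N^{1/4}\|V_J\|+\big(Nm^{j_0}(J/m)^j\big)^{1/2}\|V_{j_0}\|\Big).
\end{equation}

\medskip

{\bf Step 2: tails.} Define $V_l[h]$ in the same way for any holomorphic map $h$. This is a seminorm in $h$. For $0<s\le s_0$ put $r_1=(1-s/2)/(1-s)$, and define $R_1>1$ by $1-\rho+\rho R_1^2=r_1^2$. Then $R_1^2\ge1+s/\rho$. If $h$ is holomorphic near $\{|z|\le r_1\}$, Parseval's identity on $|\tau|=R_1$ gives
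\[
V_l[h]\le R_1^{-l}\Big(\frac1{2\pi}\int_0^{2\pi}\big|h(\sqrt{1-\rho}\,x+R_1e^{i\phi}\sqrt\rho\,\eta)\big|^4d\phi\Big)^{1/4}.
\]
The argument of $h$ is uniformly distributed on $r_1S$, and its direction is within $\delta/4$ of $x$. Thus
\[
\|V_l[h]\|\le(1+s/\rho)^{-l/2}\,\|h(r_1\,\cdot)\|_{L^4(S_{\delta/2})}.
\]
Now $f_{i,s}(r_1\zeta)=(2r_1)^if_{i,s/2}(\zeta)$ and $2r_1\le3$. Applying the last estimate to each term of (\ref{radial}), we find
\begin{equation}\label{V}
\|V_l\|\le3^j\Big(\int_0^{s_0}(1+s/\rho)^{-l/2}\,Y_{\delta/2}(s/2)\,\frac{ds}s+(\rho/s_0)^{l/2}\Big).
\end{equation}

\medskip

{\bf Step 3: absorption.} Assume $(P_{\gamma,j})$. For $0<\kappa<1$ put
\[
\omega(u)=u^\gamma\max(u,\kappa)^\gamma,\qquad Z=\sup_{0<s\le\delta^2<r_0^2}\frac{Y_\delta(s)}{\omega(s/\delta^2)}<\infty.
\]
We have $\omega(u)\ge u^{2\gamma}$ and $\omega(2vu)\le4^\gamma(v^\gamma+v^{2\gamma})\,\omega(u)$. If $l\ge4a+4$, then
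\[
\int_0^\infty(1+v)^{-l/2}v^{a-1}dv=\int_0^1w^{a-1}(1-w)^{l/2-a-1}dw\le\Gamma(a)(l/4)^{-a}.
\]
So for $l\ge j_0$, the estimate (\ref{V}) gives
\[
\|V_l\|\le\Big(3^j16^\gamma\big(\Gamma(\gamma)+\Gamma(2\gamma)\big)\,l^{-\gamma}Z+C'\Big)\,\omega(\rho/\delta^2),
\]
with $C'$ independent of $\kappa$. Insert this into (\ref{Y}). In the remaining range $s_0<\rho\le\delta^2$, use $Y_\delta(\rho)\le j!$. We conclude that
\begin{equation}\label{Z}
Z\le j^{Cj}\Big(N^{1/4}J^{-\gamma}+\big(Nm^{j_0}(J/m)^j\big)^{1/2}\Big)Z+C',
\end{equation}
where $C$ depends only on $\alpha$.

We may assume $\eps<4\alpha$. Choose
\[
b=\frac\eps{16\alpha}<\frac14,\qquad J=\lceil n^{1-b}\rceil,\qquad A=\frac2b\Big(14+\frac5\alpha\Big),\qquad j=\lceil A\gamma\rceil.
\]
For $n$ large we have $j_0\le j\le J\le m/2$ and $J/m\le n^{-b/2}$. Since $\gamma\ge\alpha$, we have $N\le n^{4\gamma(1-4b)}$ and $j_0\le(8+5/\alpha)\gamma$. Therefore
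\[
N^{1/4}J^{-\gamma}\le n^{-3b\gamma},\qquad Nm^{j_0}(J/m)^j\le n^{-2\gamma}.
\]
Moreover $j\le(A+1/\alpha)\gamma$ and $\gamma\le(\log n)^2$, so $j^{Cj}\le n^{b\gamma}$ for $n$ large, uniformly in $\gamma$. The coefficient of $Z$ on the right of (\ref{Z}) is thus at most $2n^{-2b\alpha}\le1/2$. Hence $Z\le2C'$, and letting $\kappa\to0$ proves (\ref{double}).
\end{proof}

\section{Proof of Proposition \ref{reg}}

The idea is that the CR derivatives of order at most $k$ are linearly dependent. This relation controls the component of a high derivative of $F$ normal to their span, and the sphere equation controls the remaining component.

\begin{proof}[Proof of Proposition \ref{reg}]
After a Cayley transform of the source, $F$ is defined on $\HH_\nu=\{(z,w)\in\CC^{\nu-1}\times\CC:\ \rho>0\}$, where $\rho={\rm Im}\,w-|z|^2$. It is $C^{k+1}$ up to an open set $U\subset\p\HH_\nu$, on which $|F|=1$. Put $T=\p/\p w$ and $L_i=\p/\p z_i+2\sqrt{-1}\,\ov z_iT$. The maps $L^\mu T^iF$ are holomorphic in $w$, and
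\begin{equation}\label{dbar}
\frac\p{\p\ov z_i}L^\mu F=2\sqrt{-1}\,\mu_i\,L^{\mu-e_i}TF.
\end{equation}

Choose a total order $\prec$, compatible with length, on the multi-indices $\mu$ with $|\mu|\le k$. There are more than $N$ of them. Let $\beta$ be the first one such that the vectors $L^\mu F$, $\mu\preceq\beta$, are dependent at every point of $U$. Then $\beta\ne0$, and the vectors $L^\mu F$, $\mu\prec\beta$, are independent near some $q\in U$. Let $\cal E$ be their span. After reordering the components, $F=(F',F'')$ and $\cal E$ is the graph of a matrix $\cal B$, which is a rational function of these vectors, regular near $q$. The map
\[
{\cal D}=L^\beta F''-{\cal B}\,L^\beta F'
\]
vanishes on the boundary near $q$ and is holomorphic in $w$. Hence ${\cal D}\equiv0$ near $q$.

For $s\in\{k+\frac34,\,k+\frac54,\,k+\frac74,\dots\}$, let $(H_s)$ be the statement that $T^MF=O(\rho^{s-M})$ near $q$ for some integer $M>s$. It holds for the first value of $s$. It implies, near $q$,
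\begin{equation}\label{H}
L^\mu T^iF=O\big(1+\rho^{\,s-i-|\mu|/2}\big)\qquad\text{for all }\mu,i.
\end{equation}
To see this, apply Cauchy's estimates to $(T^MF)(z+\zeta,\,w+2\sqrt{-1}\la\zeta,z\ra+\tau)$ on $\{|\zeta|^2<\rho/4,\ |\tau|<\rho/4\}$, and then integrate $M$ times in ${\rm Im}\,w$. We show that $(H_s)$ implies $(H_{s+1/2})$. Fix $M>s+1$.

\medskip

{\bf The component normal to $\cal E$.} Regard $\cal D$ as a rational function of the $L^\mu F$, $\mu\preceq\beta$, and apply $T^{M-|\beta|}\p_{\ov z}^\beta$ to ${\cal D}=0$. By (\ref{dbar}), $\p_{\ov z}^\beta L^\mu F=0$ for $\mu\prec\beta$. So the terms of the chain rule with a single differentiated factor add up to a nonzero constant times $T^MF''-{\cal B}\,T^MF'$.

Every other term has a bounded coefficient and at least two factors $T^i\p_{\ov z}^\gamma L^\mu F$. Their weights $v=i+|\gamma|/2$ are at least $1/2$ and add up to $M-|\beta|/2$. By (\ref{dbar}) and (\ref{H}), each factor is $O(1+\rho^{s'-v})$, where $s'=s-|\beta|/2\ge1/2$. Expand the product of these bounds. A term containing one power of $\rho$ has exponent at least $s'-(M-|\beta|/2-1/2)=s+1/2-M$. A term containing several has exponent at least $2s'-(M-|\beta|/2)\ge s+1/2-M$. Hence
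\begin{equation}\label{normal}
{\rm dist}(T^MF,{\cal E})=O(\rho^{\,s+1/2-M}).
\end{equation}

\medskip

{\bf The component along $\cal E$.} Let $\mu\prec\beta$. Applying $L^\mu$ to $|F|^2=1$ shows that $\la F,L^\mu F\ra$ is constant on $U$. Fix $z$, and consider $u=F$ and $v=L^\mu F$ as functions of $\tau=w-\sqrt{-1}|z|^2$ on an upper half-disc with diameter $I$. By (\ref{H}), $u$ is $C^s$ and $v$ is Lipschitz, uniformly in $z$.

Let $\tau$ be near the center of $I$, so that ${\rm Im}\,\tau=\rho$. Let $P$ be the Taylor polynomial of $u$ of degree $\lfloor s\rfloor$ at ${\rm Re}\,\tau$. Integrate the constant function
\[
\la u(t),v(t)\ra=\la u(t),v(\tau)\ra+\la P(t),v(t)-v(\tau)\ra+\la u(t)-P(t),v(t)-v(\tau)\ra
\]
against $(t-\tau)^{-M-1}dt$ over $I$. The left side gives $O(1)$. By Cauchy's formula, the first term on the right gives $\frac{2\pi\sqrt{-1}}{M!}\la u^{(M)}(\tau),v(\tau)\ra+O(1)$. The second term extends holomorphically in $t$ to the lower half-disc, so it gives $O(1)$. The third is $O(|t-\tau|^{s+1})$, so it gives $O(\rho^{s+1-M})$. Thus
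\begin{equation}\label{tangent}
\la T^MF,L^\mu F\ra=O(\rho^{\,s+1-M})\qquad(\mu\prec\beta).
\end{equation}

\medskip

The estimates (\ref{normal}) and (\ref{tangent}) give $(H_{s+1/2})$. So $(H_s)$ holds for all $s$. By (\ref{H}), $F$ is of class $C^N$ up to the boundary near $q$, and Theorem \ref{forst} applies.
\end{proof}

\section{Proof of Proposition \ref{step}}

We drop the index $q$ from $\rho_q,t_q,a_q,\KK_q,W_q$, and write $F=F_{q-1}$. The symbol $o(1)$ denotes a quantity that tends to $0$ with $\rho_0$, for fixed $n$, uniformly in all other data. The constants $C$ do not depend on $C_0$.

\begin{proof}[Proof of Proposition \ref{step}]
{\bf Step 1: a net of peak functions.} Let $Y\subset S$ be a maximal set with $d(y,y')\ge r:=n^{-B}\rho$ for $y\ne y'$. Partition $S$ into Borel sets $S_y\subset\{d(\cdot,y)<r\}$, $y\in Y$. By (\ref{vol}), $\sigma(S_y)\le\rho^n$ and
\begin{equation}\label{count}
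\#\{y\in Y:\ d(x,y)\le R'\rho\}\le(Cn^BR')^n\qquad(R'\ge1).
\end{equation}
Summing over dyadic shells and using $R=n^{3B}$, we get
\begin{equation}\label{shell}
\sum_{y\in Y}\big(R+d(x,y)/\rho\big)^{-2n+k+1}\le(Cn^{-B/2})^n.
\end{equation}

Say that $z$ is \emph{close} to $x\in S$ if $\big||z|-1\big|$ and $d(z/|z|,x)$ are at most $10^3t$. Put $D_y=1+d(x,y)/\rho$. Since $t=\rho/n$, for $z$ close to $x$ we have $|\KK(z,y)|\le C|\KK(z/|z|,y)|$, and $D_y$ is comparable to $1+d(z/|z|,y)/\rho$. For $y'\in S_y$, splitting $z$ and $y'$ along $y$ and $y^\perp$ gives
\[
|\la z,y'-y\ra|\le C\big(r+\sqrt{r\rho D_y}\big)\le Cn^{-B/2}\,|1+\rho-\la z,y\ra|.
\]
Hence $\KK(z,y')=\KK(z,y)(1+O(n^{1-B/2}))$. Put $b_y=\int_{S_y}b\,d\sigma$. For $z,w$ close to $x$, the estimates (\ref{K1}), (\ref{K2}) and (\ref{shell}) now give
\begin{gather}
\sum_yb_y|\KK(z,y)|^2D_y^{k+1}\le Ca^2,\label{var}\\
\Big|\sum_yb_y\KK(z,y)\ov{\KK(w,y)}-\int_Sb\,\KK(z,\cdot)\ov{\KK(w,\cdot)}\,d\sigma\Big|\le Cn^{1-B/2}a^2,\label{disc}\\
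\sum_{d(x,y)>R\rho}\sqrt{b_y}\,|\KK(z,y)|D_y^{k+1}\le2^{-n}a,\qquad\sum_y\sqrt{b_y}\,|\KK(z,y)|\le C_na.\label{far}
\end{gather}

\medskip

{\bf Step 2: normal directions.} Let ${\cal T}_y$ be the Taylor polynomial of weight $k$ from Lemma \ref{taylor}. The components of $\Phi$ span all polynomials of degree at most $k$. So the coefficient vectors of ${\cal T}_y\Phi$ are linearly independent, uniformly in $y$. By (\ref{adm}) and Cauchy's estimates, the coefficients of ${\cal T}_y(F-F_0)$ are bounded by
\[
C_n(1+C_0)\sum_pa_pt_p^{-k/2}=o(1),
\]
because $\alpha>k/2$. Let $\iota$ be the inclusion of $\CC^M$ as the block $q\bmod H$. It follows that there is a linear map $h_y$ from $\CC^M$ to the base block, of norm $o(1)$, such that the range of $V_y=h_y+\iota$ is orthogonal to all coefficients of ${\cal T}_yF$.

Let $w$ be close to $x$. Then $V_y^*F(w)=V_y^*(F-{\cal T}_yF)(w)$. We apply Lemma \ref{taylor}, in which $D\le C\rho D_y$, to $F_0$ and to each $W_p$, $p<q$. Note that
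\[
a_p(\rho/t_p)^{(k+1)/2}=a\,n^{(k+1)/2}\lambda^{-\kappa(q-p)}.
\]
The map $\iota^*$ annihilates $F_0$ and all $W_p$ with $p\not\equiv q\pmod H$, while $h_y^*$ has norm $o(1)$. Since $\kappa H\ge k+2$, we obtain
\begin{equation}\label{cross}
|V_y^*F(w)|\le\big(CC_0\,n^{(k+1)/2}\lambda^{-\kappa H}+o(1)\big)\,aD_y^{(k+1)/2}\le aD_y^{(k+1)/2}.
\end{equation}

\medskip

{\bf Step 3: random signs.} Let $\xi_y\in\{\pm1\}^M$, $y\in Y$, be independent and uniformly distributed. Put
\[
W(z)=\frac1{\sqrt M}\sum_y\sqrt{b_y}\,\KK(z,y)\,V_y\xi_y.
\]
Write $W=W^0+W^1$ according to $V_y=h_y+\iota$. By (\ref{far}) and the maximum principle, $|W^0|=o(1)a$ on $\{|z|^2\le1+t\}$. Let $m=\lceil n\log^2n\rceil\le M$, and define the map $X=(X_1,X_2,X_3)$, holomorphic in $(z,\ov w)$, by
\begin{align*}
X_1&=a^{-2}\sqrt{M/m}\,\Big(\la W^1(z),W^1(w)\ra-\sum_yb_y\KK(z,y)\ov{\KK(w,y)}\Big),\\
X_2&=a^{-2}\sqrt{M/m}\;\la W(z),F(w)\ra,\\
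X_3&=a^{-1}\big(W^1(z),\ov{W^1(w)}\big).
\end{align*}
For $x\in Y$, let $X^x$ be obtained from $X$ by restricting all sums over $y$, including the one defining $W$, to $d(x,y)\le R\rho$. We claim that
\begin{equation}\label{moment}
\big(\mathbb E|X^x(z,w)|^m\big)^{1/m}\le C\qquad\text{for }z,w\text{ close to }x.
\end{equation}

Indeed, the truncated $W^1$ equals $M^{-1/2}(g_1,\dots,g_M)$, where the $g_i$ are independent Rademacher sums of variance at most $Ca^2$, by (\ref{var}). The products $g_i(z)\ov{g_i(w)}$ are therefore independent and subexponential at scale $Ca^2$. Bernstein's inequality \cite[Section 2.8]{Ve18} bounds the $L^m$ norm of their centered average by $Ca^2(\sqrt{m/M}+m/M)$. This controls $X_1^x$ and, on taking $w=z$, also $X_3^x$. The truncation of $\la W(z),F(w)\ra$ is a Rademacher sum of variance at most $Ca^4/M$, by (\ref{var}) and (\ref{cross}). So Khintchine's inequality controls $X_2^x$, and (\ref{moment}) follows.

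\medskip

{\bf Step 4: the local lemma.} For $x\in Y$ write $z=z_1x+z'$ and $w=w_1x+w'$ with $z',w'\perp x$, and put
\[
U_x(s)=\{(z,w):\ \la z,w\ra=1,\ |z_1-1|\le st,\ |z'|^2\le st,\ |w'|^2\le st\}.
\]
In the holomorphic coordinates $(z_1,z',\ov{w'})$, this set is a product of a disc and two balls. If $(z,w)\in U_x(48)$, then $z$ and $w$ are close to $x$. If $(z,w)\in\Omega_t$, then $|z-w|^2\le2t$ and $\big||z|-1\big|\le t$. Choosing $x\in Y$ with $d(x,z/|z|)<r$, we get $(z,w)\in U_x(12)$. So the sets $U_x(12)$ cover $\Omega_t$.

By the mean value inequality, the supremum of $|X^x|^m$ on $U_x(12)$ is at most $2^{4n}$ times its average on $U_x(48)$. By (\ref{moment}) and Markov's inequality, there is $C_1=C_1(\alpha,\eps)$ such that the event
\[
{\cal A}_x=\Big\{\sup_{U_x(12)}|X^x|>C_1\Big\}
\]
has probability at most $e^{-m}$. This event is independent of the family of all ${\cal A}_{x'}$ with $d(x,x')>4R\rho$. By (\ref{count}), the number of the remaining $x'$ is $e^{O(n\log n)}\le e^{m-2}$.

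The Lov\'asz local lemma \cite[Corollary 5.1.2]{AS16} says the following. If finitely many events each have probability at most $\pi$, each is independent of the family of all but $D$ of the others, and $e\pi(D+1)\le1$, then with positive probability none of them occurs. We can thus fix signs for which no ${\cal A}_x$ occurs. By (\ref{far}) and (\ref{cross}), restoring the omitted terms changes $X^x$ by at most $C2^{-n}\sqrt M\le1$ on $U_x(12)$. Hence
\[
|X|\le C_0:=C_1+1\qquad\text{on }\Omega_t.
\]

\medskip

{\bf Step 5: conclusion.} If $|z|^2=1+t$, then $(z,z/|z|^2)\in\Omega_t$. So the bound on $X_3$ and the maximum principle show that $W$ is admissible. The set $\Omega_t$ is symmetric in $z$ and $w$. The bounds on $X_1$, $X_2$ and $W^0$, together with (\ref{disc}), therefore give
\[
|E_q|\le\big(C\sqrt{m/M}+Cn^{1-B/2}+o(1)\big)a^2\qquad\text{on }\Omega_t.
\]
By the choice of $M$ and $B$, the right side is at most $n^{-\eps/4}\lambda^{-2\alpha}a^2=n^{-\eps/4}a_{q+1}^2$. This proves (a).

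The same bounds give $|W^1|^2\ge P_qb-a^2/4\ge a^2/4$ on $S$. Finally, let $z=(1-s)x$ with $x\in S$ and $R\rho\le s\le1/2$. Then
\[
|1+\rho-\la z,y\ra|\ge\big(R\rho+d(x,y)\big)/3.
\]
The bound on $c_\rho$ in (\ref{K1}), together with (\ref{shell}), gives $|W^1(z)|\le(Cn^{-B/2})^na\le2^{-n}a$. This proves (b).
\end{proof}

All three propositions are now established, and with them Theorem \ref{main}.

\end{document}
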